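\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\hat{\mathbb{P}}}
\newcommand{\hE}{\hat{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}

\title{Propagation speed of premalignant clones\\ in tissue of arbitrary thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mutant clone in stratified epithelium spreads through a basal zone whose thickness varies between tissues. Foo, Gunnarsson, Leder and Storey modeled this spread by the biased voter model on $w$ stacked planar lattices, and they found the leading term of the propagation speed as the selective advantage $\beta$ tends to zero with $w$ fixed. We prove a three-term expansion of the speed which is uniform over all thicknesses $1\le w\le\infty$ and all horizontal directions. The leading term passes from two- to three-dimensional behavior when $w$ is of order $\log(1/\beta)$. The next two terms are corrections of Brunet--Derrida type with explicit constants. They are governed by an effective population size which keeps growing with $w$ until $w$ is of order $\beta^{-1/2}\log^{3/2}(1/\beta)$.
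\end{abstract}

\section{Introduction}

Many epithelial cancers arise inside a field of premalignant cells, formed by the slow expansion of a clone with a small selective advantage. The speed of this expansion affects both when cancer appears and how much altered tissue surrounds it. A standard model for the expansion is the biased voter model of Williams and Bjerknes \cite{WB}. Bramson and Griffeath \cite{BG1,BG2} proved that a surviving clone grows linearly and has a limiting shape.

The speed is not known explicitly, but it can be studied as the advantage $\beta$ tends to zero. Durrett, Foo and Leder \cite{DFL} obtained leading-order asymptotics on $\Z^d$, building on Durrett and Z\"ahle \cite{DZ}. Foo, Gunnarsson, Leder and Storey \cite{FGLS} treated a tissue with $w$ layers, and corrected a time normalization in \cite{DFL}. Their main theorem states that for each fixed $w$, the speed satisfies
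\begin{equation}\label{eq:old}
c_w(\beta)\sim p_w\sqrt{\pi w\beta/\log(1/\beta)},\qquad \beta\to0,
\end{equation}
where $p_w$ is the fraction of a cell's neighbors that lie in its own layer. Related work includes a shape theorem for death-birth dynamics \cite{FGLSi} and a branching Brownian limit for the dual of the spatial $\Lambda$-Fleming--Viot process with selection \cite{EFPS}.

Formula \eqref{eq:old} leaves two questions open. Its right-hand side is unbounded in $w$, so it must fail for thick tissue, and one would like a formula that covers every thickness. It also comes with no error term, although the error can be expected to be unusually large. Brunet and Derrida \cite{BD} predicted that a Fisher--KPP front with local population size $N$ is slowed by an amount of order $1/\log^2N$, and a further term of order $\log\log N/\log^3N$ was predicted in \cite{BDMM}. The first correction was proved by B\'erard and Gou\'er\'e \cite{BeGo} for branching random walk with selection, and by Mueller, Mytnik and Quastel \cite{MMQ} for the noisy Fisher--KPP equation, with an error of the order of the second. Maillard \cite{Ma} described the front of branching Brownian motion with selection on the time scale $\log^3N$. The results just cited concern one-dimensional fronts.

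In this work, we answer both questions. We determine the leading term and both corrections for the biased voter model, uniformly in the thickness. The model has one cell per site, so the role of $N$ is played by an effective population size which has to be identified. Transverse motion along the front contributes to the second correction, whose coefficient therefore differs from the one predicted in \cite{BDMM} for one dimension.

The proof borrows several ideas. Discarding dual particles that quickly meet their parents comes from \cite{DZ} and is central to \cite{FGLS}. The use of a strip of width $L$ over times of order $L^3$, with exponential and sine weights, follows Berestycki, Berestycki and Schweinsberg \cite{BBS}. We also use the self-duality of Sudbury and Lloyd \cite{SL}, a density argument of Bramson and Griffeath \cite{BG3}, the spine decomposition \cite{Ly}, and fractional moments summed over spatial cells, as in the theory of directed polymers \cite{CV,La}.

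Section \ref{sec:model} defines the model and states the result. Section \ref{sec:outline} sets out the argument as a sequence of lemmas, from which the theorem is deduced in Section \ref{sec:main}. Section \ref{sec:app} discusses consequences for clonal growth, and Section \ref{sec:proofs} proves the lemmas.

\begin{notation*}
The letters $C,c$ denote positive absolute constants that may change from line to line, and $C_K,c_K$ may depend on a parameter $K$. The constants implied by $O(\cdot)$ are absolute, and $f\asymp f'$ means $cf'\le f\le Cf'$. Throughout, $\beta$ is smaller than a suitable absolute constant. We write $x_+=\max\{x,0\}$.
\end{notation*}

\section{Model of clonal spread and statement of main result}\label{sec:model}

Let $\Gamma:=\Z^2\times\Z_w$, where $\Z_w:=\Z/w\Z$ and $\Z_\infty:=\Z$. Two distinct sites are neighbors if they differ by $\pm1$ in one coordinate and agree in the others. Thus $p_1=1$, $p_2=4/5$, and $p_w=2/3$ for $3\le w\le\infty$. We write $|x|$ for the Euclidean length of $x$, with the third coordinate measured along the cycle.

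Every site holds a normal or a mutant cell, and these divide at rates $1$ and $1+\beta$, respectively. A dividing cell imposes its type on a uniformly chosen neighbor. Let $\xi_t^A$ be the set of mutant sites at time $t$ when $\xi_0^A=A$. The clone $\xi_t^0$ started from the origin survives with probability $\beta/(1+\beta)$.

By the shape theorem (\cite{BG1,BG2} for $w\in\{1,\infty\}$, and \cite{FGLS} for the remaining $w$), there is a compact convex set $D\subset\R^2$ such that almost surely on survival, the horizontal projection of $\xi^0_t$, divided by $t$, converges to $D$ in the Hausdorff metric. For a horizontal unit vector $\bu$, the propagation speed in direction $\bu$ is therefore
\begin{equation}\label{eq:speed}
c_w(\beta,\bu):=\max_{x\in D}x\cdot\bu=\lim_{t\to\infty}t^{-1}\max_{x\in\xi_t^0}x\cdot\bu\qquad\text{a.s.\ on survival}.
\end{equation}
The speed in \eqref{eq:old} corresponds to $\bu=(1,0,0)$.

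Let $g=1.516\ldots$ be the expected number of visits to the origin of simple random walk on $\Z^3$ started there, and set
\[
G:=g+\frac{\log(1/\beta)}{\pi p_ww},\qquad
M:=\log(1/\beta)+\min\big\{w,\ \beta^{-1/2}\log^{3/2}(1/\beta)\big\}.
\]

\begin{theorem}\label{thm}
There are absolute constants $\beta_0>0$ and $C<\infty$ such that for all $0<\beta\le\beta_0$, all $w\in\{1,2,\ldots,\infty\}$ and all horizontal unit vectors $\bu$,
\[
\left|\frac{c_w(\beta,\bu)}{\sqrt{p_w\beta/G}}-\left(1-\frac{\pi^2}{2\log^2M}+\frac{9\pi^2\log\log M}{2\log^3M}\right)\right|\le\frac{C}{\log^3M}.
\]
\end{theorem}

For fixed finite $w$ and $\beta\to0$, the theorem sharpens \eqref{eq:old} to
\[
c_w(\beta,\bu)=p_w\sqrt{\frac{\pi w\beta}{\log(1/\beta)}}
\left(1-\frac{\pi^2}{2\lambda^2}+\frac{9\pi^2\log\lambda}{2\lambda^3}+O(\lambda^{-3})\right),\qquad \lambda=\log\log(1/\beta).
\]
On $\Z^3$, it gives
\[
c_\infty(\beta,\bu)=\sqrt{\frac{2\beta}{3g}}
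\left(1-\frac{2\pi^2}{\lambda^2}+\frac{48\pi^2\log\lambda}{\lambda^3}+O(\lambda^{-3})\right),\qquad \lambda=\log(1/\beta).
\]
The error in Theorem \ref{thm} has the same order as the effect of multiplying $M$ by a constant. We do not determine the term of that order.

\section{Outline of proof of main result}\label{sec:outline}

\subsection{Duality}\label{sec:dual}

A \emph{walk} is a simple random walk on $\Gamma$, with jump rate 1 unless stated otherwise. In the \emph{free process}, particles perform independent walks, and each places a daughter on a uniformly chosen neighbor at rate $\beta$. Whenever two living particles meet, declare one of them dead by any non-anticipating rule, and let dead particles have only dead daughters. The sites of the living particles form the branching coalescing random walk $\zeta_t$, which satisfies
\begin{equation}\label{eq:dual}
\P(\xi_t^A\cap B\ne\varnothing)=\P(\zeta_t^B\cap A\ne\varnothing).
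\end{equation}
The usual graphical construction realizes $\zeta$ from all starting sets and times at once. In it, $\zeta_t^{A\cup B}=\zeta_t^A\cup\zeta_t^B$, and disjoint time intervals are independent; see \cite[Section 3.1]{FGLS}. Fix $\bu$ and set $R_t:=\max_{x\in\zeta_t^0}x\cdot\bu$. The first lemma reduces the problem to the study of $R_t$.

\begin{lemma}\label{lem:transfer}
For all $t\ge0$ and $r\in\R$,
\[
\frac{\beta}{1+\beta}\,\P(R_t\ge r)\le\P(x\cdot\bu\ge r\text{ for some }x\in\xi_t^0)\le\P(R_t\ge r).
\]
\end{lemma}
\begin{proof}Section \ref{pf:transfer}.\end{proof}

\subsection{Scales and intuition for main result}

We introduce a time unit $\tau$, a length unit $\ell$ and a short time step $h$ by
\[
\tau:=\frac{G}{2\beta},\qquad \ell:=\sqrt{p_w\tau/2},\qquad \eps:=\frac1{\lceil G\sqrt M\,\rceil},\qquad h:=\eps\tau .
\]
Then $\ell/\tau=\sqrt{p_w\beta/G}$. We also set
\[
L:=\log M+\tfrac92\log\log M,\qquad a:=\frac{\pi^2}{2L^2},\qquad v:=\sqrt{1-2a},\qquad T:=\lfloor10^{-5}L^3\rfloor .
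\]
Since $M\ge\log(1/\beta)$, both $M$ and $L$ are large uniformly in $w$, and $0.95\le v<1$. The definitions give
\begin{equation}\label{eq:sizes}
\begin{gathered}
M\le\beta^{-3/5},\qquad Gw\asymp w+\log(1/\beta)\ge M,\qquad \beta h\asymp M^{-1/2},\\
h\ge M,\qquad cM^{-3/2}\le\eps\le M^{-1/2},\qquad e^{2aT}\le M^{1/1000}.
\end{gathered}
\end{equation}
The choice of $L$ is dictated by the relation
\begin{equation}\label{eq:volume}
\beta\ell^2L^{9/2}\min\{w,\ell L^{3/2}\}\asymp e^L .
\end{equation}
Since $\beta\ell^2\asymp G$, this amounts to $G\min\{w,\ell L^{3/2}\}\asymp M$. If $w\le\beta^{-1/2}$, the left-hand side equals $Gw\asymp M$. Otherwise $G\asymp1$, $\ell\asymp\beta^{-1/2}$ and $L\asymp\log(1/\beta)$, and the relation follows again.

The heuristic behind the proof is as follows. A daughter escapes her parent with probability about $1/G$. In the units $\tau$ and $\ell$, the dual thus resembles a branching Brownian motion of rate $1/2$, for which a strip of width $L$ moving at speed $v$ is critical. Behind the strip, the dual saturates at density of order $\beta$. The population in the strip relaxes in time $L^3$, during which particles diffuse a transverse distance $L^{3/2}$. In that time, the saturated part of a column of width $L^{3/2}$ sends about
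\[
L^3\cdot\beta\ell^2L^{3/2}\min\{w,\ell L^{3/2}\}\cdot e^{-L}
\]
particles to the leading edge of the strip. Relation \eqref{eq:volume} says that this number is of order one.

\subsection{Fundamental estimates for dual process}

Let $P_t(x)$ be the probability that a walk from 0 is at $x$ at time $t$, and set
\[
V(t):=t\min\{w,\sqrt t\},\qquad H(t):=\int_0^{2t}P_s(0)\,ds.
\]
Let $\gamma(t)$ be the probability that two independent walks, started at 0 and at a uniformly chosen neighbor of 0, have not met by time $t$.

\begin{lemma}[Escape probability]\label{lem:escape}
For $t\ge1$, we have $\int_0^t\gamma(s)\,ds\le Ct/H(t)$. For $1/(\beta M)\le t\le2/\beta$, we have $H(t)=G(1+O(M^{-1/3}))$. Both $\gamma(2h)$ and $h^{-1}\int_0^h\gamma(s)\,ds$ equal $G^{-1}(1+O(M^{-1/3}))$.
\end{lemma}
\begin{proof}Section \ref{pf:escape}.\end{proof}

We observe the dual in steps of length $h$. The upper bound uses the one-step mean $\mu^+(z):=\P(z\in\zeta_h^0)$. The lower bound uses a simpler object, which we call a \emph{family}. It consists of a parent, who walks for time $h$, and the first daughter she produces in that time, if any. The daughter walks independently, does not branch, and is removed if she meets her parent. The one or two particles present at the end are the \emph{children}. Let $\mu^-(z)$ be the mean number of children at $z$ for a family started at 0. From now on, $\mu$ denotes either $\mu^+$ or $\mu^-$.

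\begin{lemma}[One step]\label{lem:step}
For $t\ge0$, we have $\E|\zeta_t^0|\le1+\beta e^{\beta t}\int_0^t\gamma(s)\,ds$. Moreover, $\mu=P_h+\nu$, where
\[
0\le\nu\le2P_{(1+\beta)h},\qquad \sum_z\nu(z)=\frac\eps2\big(1+O(M^{-1/3})\big).
\]
\end{lemma}
\begin{proof}Section \ref{pf:step}.\end{proof}

\begin{lemma}[Saturation]\label{lem:density}
For all $A\subseteq\Gamma$, $x\in\Gamma$ and $t\ge\tau$, we have $\P(x\in\zeta_t^A)\le C\beta$.
\end{lemma}
\begin{proof}Section \ref{pf:density}.\end{proof}

\subsection{Lineages in a moving frame}

We now measure time in units of $\tau$, write $\eta_t:=\zeta_{t\tau}$, and call the multiples of $\eps$ \emph{grid times}. Integers are grid times. Let $\bu^\perp$ be a horizontal unit vector orthogonal to $\bu$. A site $z$ at time $t$ has \emph{height} $X$ and \emph{transverse position} $Y$, given by
\[
X:=z\cdot\bu/\ell-vt,\qquad Y:=(z\cdot\bu^\perp/\ell,\ z_3/\ell)\in\mathbb Y:=\R\times\big(\R/(w/\ell)\Z\big),
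\]
with $\mathbb Y=\R^2$ if $w=\infty$. The origin of these coordinates may be placed anywhere, and all estimates below are uniform in this choice.

A \emph{path} is a sequence of sites indexed by consecutive grid times. Its \emph{mass} is the product of $\mu$ over its increments. Under $\hP$, let the increments be i.i.d.\ with law
\[
\Lambda^{-1}e^{v(z\cdot\bu/\ell-v\eps)}\mu(z),
\]
where $\Lambda$ is the normalizing constant. Write $S_t=(X_t,Y_t)$ for the coordinates of this random path, held constant between grid times. For any functional $F\ge0$ of paths on $[0,t]$ with a given starting site,
\begin{equation}\label{eq:m21}
\sum_{\text{paths}}\text{mass}\cdot F=\hE\big[\Lambda^{t/\eps}e^{-v(X_t-X_0)}F\big].
\end{equation}

\begin{lemma}[Brownian approximation]\label{lem:tilt}
\mbox{}
\begin{enumerate}[(1)]
\item $\Lambda^{t/\eps}\asymp e^{at}$ for $0\le t\le L^3$.
\item $\hE\exp\big(Kt^{-1/2}\max_{s\le t}|S_s-S_0|\big)\le C_K$ for $K>0$ and $1\le t\le L^3$.
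\item $S$ can be coupled with a standard Brownian motion $(B,B')$ on $\R\times\mathbb Y$, started at $S_0$, so that with probability at least $1-M^{-1/9}$, the two stay within distance $1/10$ until time $L^3$.
\item $\mu^{*j}(z)\le Ce^{-3|z|/\ell}/V(jh)$ for $1\le j\le4/\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}Section \ref{pf:tilt}.\end{proof}

For $x,y\in[0,L]$ and grid times $t\le2T$, define
\[
Q_t(x,y):=e^{at}\,\hP\big(X_s\in[0,L]\text{ for all }s\le t,\ |X_t-y|\le1\,\big|\,X_0=x\big).
\]
Set $r_t:=L^{-3}+(1+t)^{-3/2}$, and note that $\sum_{n=0}^{2T}r_n\le C$.

\begin{lemma}[Strip estimates]\label{lem:strip}
\mbox{}
\begin{enumerate}[(1)]
\item $Q_t(x,y)\le Cr_t\,e^{(L-x)/20+(L-y)/20}$.
\item $Q_t(x,y)+Q_t(y,x)\le CL^{-3}e^{(L-x+y)/20}$.
\item Let $2\le t\le2T$. The paths from a given site of height $x$ at time 0 to a given site of height $y$ at time $t$, with all heights in $[0,L]$, have total mass at most $C\beta(L^3/t)e^{-0.9(L-x+y)}$.
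\end{enumerate}
\end{lemma}
\begin{proof}Section \ref{pf:strip}.\end{proof}

\subsection{Upper bound argument}

We assign a front position to each transverse region, and control an exponential sum of these positions. Define
\[
\delta(x):=4+(\min\{x,L-x\})_+,\qquad f(x):=\delta(x)e^{v(x-L)}.
\]
Then $1/2\le(\log f)'\le3/2$ almost everywhere. For a finite nonempty set $A$ of sites at a given time, let $m(A)$ be the unique number with
\[
\sum_{z\in A}f\big(X(z)-m(A)\big)=1,
\]
and put $m(\varnothing):=-\infty$. Partition $\mathbb Y$ into rectangles with first side $L^{3/2}$ and second side between $\min\{w/\ell,L^{3/2}\}$ and $2L^{3/2}$. The sites whose transverse position lies in the $j$th rectangle form the \emph{column} $\mathcal C_j$. Set
\[
\Psi(A):=\sum_je^{m(A\cap\mathcal C_j)/4}.
\]

\begin{lemma}\label{lem:upper}
For all integers $n\ge0$, we have $\E\Psi(\eta^0_{(n+1)T})\le C\,\E\Psi(\eta^0_{nT})$.
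\end{lemma}
\begin{proof}Section \ref{pf:upper}.\end{proof}

\subsection{Lower bound argument}

We show that in a time of order $L^3$, a single particle produces a descendant whose expected loss of height is bounded. Fix an integer $b$ with $2\le b\le\sqrt L$. Let $\varphi$ be the following branching random walk, indexed by grid times. It starts from one particle of height $L-2b$. In each step, every particle is replaced by the children of an independent family, and children with height outside $[20b,L]$ are deleted. Define the time window
\[
I_b:=\Z\cap\big(2T-T/b,\ 2T-T/(b+1)\big].
\]

\begin{lemma}\label{lem:reach}
With probability at least $1-Ce^{-b/12}$, there is $n\in I_b$ such that $\varphi_n$ has a particle of height at least $L-6b$.
\end{lemma}
\begin{proof}Section \ref{pf:reach}.\end{proof}

Over so long a time, $\varphi$ contains many particles that coalescence would have removed. The next lemma shows that those near the leading edge are unlikely to be among them.

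\begin{lemma}\label{lem:collide}
The process $\varphi$ can be coupled with $\eta$, started from the same site, so that the following holds with probability at least $1-Ce^{-b}$. For every integer $n\le2T$, every particle of $\varphi_n$ of height at least $L-6b$ occupies a site of $\eta_n$.
\end{lemma}
\begin{proof}Section \ref{pf:collide}.\end{proof}

Restarting from such a particle leads to the lower bound.

\begin{lemma}\label{lem:lower}
Almost surely, $\liminf_{t\to\infty}R_t/t\ge(\ell/\tau)(v-C/T)$.
\end{lemma}
\begin{proof}Section \ref{pf:lower}.\end{proof}

\section{Proof of main result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm}]
Since $f(L)>1$, every site of a finite set $A$ has height below $m(A)+L$. Lemma \ref{lem:upper} and Markov's inequality therefore give
\[
\P\big(R_{nT\tau}/\ell-vnT\ge C_1n\big)\le e^{(L-C_1n)/4}\,C^n\,\Psi(\{0\}),
\]
which tends to zero as $n\to\infty$ if $C_1$ is a large absolute constant. The clone survives with positive probability, so \eqref{eq:speed} and the second inequality of Lemma \ref{lem:transfer} show that $c_w(\beta,\bu)\le(\ell/\tau)(v+C_1/T)$.

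Next, let $s>c_w(\beta,\bu)$. By \eqref{eq:speed}, the probability that $x\cdot\bu\ge st$ for some $x\in\xi_t^0$ tends to zero. By the first inequality of Lemma \ref{lem:transfer}, so does $\P(R_t\ge st)$. Lemma \ref{lem:lower} then forces $s\ge(\ell/\tau)(v-C/T)$. We conclude that
\[
\frac{c_w(\beta,\bu)}{\sqrt{p_w\beta/G}}=v+O(L^{-3})=1-\frac{\pi^2}{2(\log M+\frac92\log\log M)^2}+O(L^{-3}).
\]
Expanding the fraction completes the proof.
\end{proof}

\section{Application to clonal growth in thick tissue}\label{sec:app}

The leading term in Theorem \ref{thm} can be written as
\[
p_w\sqrt{\frac{\pi w\beta}{\log(1/\beta)+\pi gp_ww}} .
\]
If $w$ varies with $\beta$, formula \eqref{eq:old} therefore holds if and only if $w=o(\log(1/\beta))$. Likewise, $c_w\sim c_\infty$ if and only if $w/\log(1/\beta)\to\infty$. The latter threshold is far below the distance $\beta^{-1/2}$ that a lineage travels between births.

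Since the theorem is uniform in $\bu$, the shape $D$ lies between two concentric disks whose radii have ratio $1+O(\log^{-3}M)$. For finite $w$, the shape theorem in \cite{FGLS} gives $|\xi_t^0|\sim w\,\mathrm{area}(D)\,t^2$ on survival. As $n\to\infty$, the time needed to reach $n$ cells is thus asymptotic to
\[
\big(1+O(\log^{-2}M)\big)\,\frac1{\pi p_ww}\sqrt{\frac{n\,(\log(1/\beta)+\pi gp_ww)}{\beta}} .
\]
Additional layers accelerate growth in proportion to $p_ww$ in thin tissue, as found in \cite{FGLS}, but only in proportion to $\sqrt w$ beyond the threshold. These statements are asymptotic, and we make no claim about their numerical accuracy at a given $\beta$.

\section{Proofs of lemmas}\label{sec:proofs}

Time is unscaled in the proofs of Lemmas \ref{lem:transfer}--\ref{lem:density}. The coordinates of a walk are independent, so the standard local estimates on $\Z$, summed over translates by $w\Z$ in the third coordinate, give for $t\ge1$ and $K>0$,
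\begin{equation}\label{eq:heat}
P_t(x)\le\frac{C_K}{V(t)}e^{-K|x|/\sqrt t},\qquad\text{and}\qquad P_t(x)\ge\frac{c_K}{V(t)}\ \text{ if }|x|\le K\sqrt t .
\end{equation}
In particular, $\sum_xP_t(x)e^{K|x|/\sqrt t}\le C_K$.

\subsection{Proof of Lemma \ref{lem:transfer}}\label{pf:transfer}

For finite $A,B$, put $F(A,B):=(1+\beta)^{-|A\cap B|}$. The model is self-dual, in the sense that $\E F(\xi_t^A,B)=\E F(A,\xi_t^B)$; see \cite{SL} and \cite[Section 3.7]{SSV}. Indeed, the generator acting on $A$ maps $F$ to $\beta F\cdot(|A\cap B|-n(A,B)/\deg\Gamma)$, where $n(A,B)$ counts the neighboring pairs in $A\times B$, and this is symmetric in $A$ and $B$. Taking $A=\{0\}$ and using \eqref{eq:dual}, we get
\[
\E\big[1-(1+\beta)^{-|\xi_t^0\cap B|}\big]=\frac\beta{1+\beta}\,\P(\zeta_t^0\cap B\ne\varnothing).
\]
By monotone convergence, this extends to $B=\{x:x\cdot\bu\ge r\}$. The integrand vanishes if $\xi_t^0\cap B$ is empty, and otherwise it lies between $\beta/(1+\beta)$ and 1. \qed

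\subsection{Proof of Lemma \ref{lem:escape}}\label{pf:escape}

For $w\ge3$ and $s\le w^2$, the return probability $P_s(0)$ differs from its counterpart on $\Z^3$ by $O(w^{-3})$, as one sees by summing the kernel on $\Z^3$ over the sites $(0,0,kw)$, $k\ne0$. For all finite $w$ and $s\ge w^2$, the local limit theorem on $\Z^2$ and the Fourier expansion on $\Z_w$ give $P_s(0)=(\pi p_wws)^{-1}(1+O(w^2/s))$. Integrating, we obtain
\[
H(t)=g+\frac{\log t}{\pi p_ww}+O\Big(\frac{\log(2w)}w+t^{-1/2}\Big),\qquad t\ge1,
\]
where the terms involving $w$ vanish if $w=\infty$. For $1/(\beta M)\le t\le2/\beta$, it follows from \eqref{eq:sizes} that
\[
|H(t)/G-1|\le C(\log M)/M+C\sqrt{\beta M}\le CM^{-1/3}.
\]

As in \cite{DE}, decompose a rate-2 walk from 0 according to its last visit to 0. This gives
\begin{equation}\label{eq:last}
1=P_{2t}(0)+\int_0^t2P_{2s}(0)\gamma(t-s)\,ds .
\end{equation}
Since $\gamma$ is decreasing, $\gamma(t)\le1/H(t)$. For $1\le s\le t$, \eqref{eq:heat} yields $H(t)\le H(s)+C\log(t/s)\le CH(s)\sqrt{t/s}$. Hence $\int_0^t\gamma\le Ct/H(t)$. With $h_0:=1/(\beta M)$, we get
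\[
\int_0^h\gamma(s)\,ds\le\frac{Ch_0+h}{H(h_0)}=\frac hG\big(1+O(M^{-1/3})\big).
\]
Finally, apply \eqref{eq:last} at $t=4h$ and split the integral at $2h$:
\[
1\le H(2h)\gamma(2h)+\frac{Ch}{V(h)G}\le H(2h)\gamma(2h)+\frac C{Gw}+\frac C{\sqrt h}.
\]
Thus $\gamma(2h)\ge G^{-1}(1-CM^{-1/3})$. Since $h\gamma(2h)\le\int_0^h\gamma$, both remaining claims follow. \qed

\subsection{Proof of Lemma \ref{lem:step}}\label{pf:step}

In the free process, the expected sum of a functional over the ancestral lines at time $t$ is $e^{\beta t}$ times its expectation for a walk of rate $1+\beta$. This gives $\mu^+\le e^{\beta h}P_{(1+\beta)h}$.

Construct $\zeta^0$ by a rule that never kills the initial particle. The line of any other living particle at time $t$ left the initial particle at some time $s$ and has not met it since. The difference of the two lines has rate $2+\beta\ge2$, so
\[
\E|\zeta_t^0|\le1+\int_0^t\beta e^{\beta(t-s)}\gamma(t-s)\,ds .
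\]
If the rule gives second priority to the first daughter of the initial particle, the children of the resulting family are alive at time $h$. Hence $P_h\le\mu^-\le\mu^+$. Also, $\mu^-$ has total mass $1+\int_0^h\beta e^{-\beta s}\gamma(h-s)\,ds$. For either measure, $\sum_z\nu(z)$ is therefore within a factor $e^{\beta h}$ of $\beta\int_0^h\gamma$. Now use Lemma \ref{lem:escape} and $\beta h/G=\eps/2$. \qed

\subsection{Proof of Lemma \ref{lem:density}}\label{pf:density}

We adapt the argument of \cite{BG3} to allow for branching. The density $\rho(t):=\P(0\in\zeta_t^\Gamma)=\P(\xi_t^0\ne\varnothing)$ is nonincreasing, and it suffices to show that $\rho(\tau)\le C\beta$.

Suppose that $\rho:=\rho(t)\ge K\beta$, where $K\ge64$ is a constant to be chosen. Let $n$ be the least positive integer with $V(n^2)\ge2/\rho$, and put $s:=n^2$. Then $1\le s\le V(s)\le16/\rho$, so $s\le\min\{1/\beta,\tau/2\}$. Tile $\Gamma$ periodically by boxes with horizontal sides $n$ and vertical side between $\min\{n,w\}$ and $2n$. In each box, group the points of $\zeta_t^\Gamma$ into pairs, leaving at most one over. Each box has at least $2/\rho$ sites, so the mean number of pairs per site is at least $\rho/4$.

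By \eqref{eq:heat} and the strong Markov property, walks started from a pair $x,y$ meet within time $s$ with probability at least
\[
\frac{\int_0^sP_{2r}(x-y)\,dr}{\int_0^sP_{2r}(0)\,dr}\ge\frac{cs}{V(s)H(s)}\ge\frac{c\rho s}{H(s)} .
\]
If they meet, then $\zeta_s^x$ and $\zeta_s^y$ intersect. Thus $\E|\zeta_s^{\{x,y\}}|\le2\E|\zeta_s^0|-c\rho s/H(s)$. Lemmas \ref{lem:escape} and \ref{lem:step} give $\E|\zeta_s^0|\le1+C\beta s/H(s)$ and $H(s)\le2G$. Using additivity and averaging over space, we get
\[
\rho(t+s)\le\rho+(C\beta\rho-c\rho^2)\frac s{H(s)}\le\rho-\frac{c'\rho^2s}{G}
\]
for an absolute constant $c'>0$, provided that $K$ is large. Hence $1/\rho(t+s)\ge1/\rho(t)+c's/G$.

Start at $t=0$ and repeat this step until $\rho(t)<K\beta$ or $t\ge\tau/2$. The procedure ends by time $\tau$. In the second case, $1/\rho(t)\ge c'\tau/(2G)=c'/(4\beta)$. \qed

\subsection{Proof of Lemma \ref{lem:tilt}}\label{pf:tilt}

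We have $\eps\ell^2=p_wh/2$, and in particular $\ell^{-2}\le C\eps$. Lemma \ref{lem:step} and \eqref{eq:heat} give
\begin{equation}\label{eq:tail}
\sum_{|z|>\ell\eps^{1/4}}\mu(z)e^{K|z|/\ell}\le C_K\exp(-\eps^{-1/4}).
\end{equation}

(1) Each horizontal coordinate of a walk jumps at rate $p_w/2$, so
\[
\sum_zP_h(z)e^{vz\cdot\bu/\ell}=\exp\Big(\eps\ell^2\sum_{i=1}^2\big(\cosh(v\bu_i/\ell)-1\big)\Big)=e^{\eps v^2/2+O(\eps^2)}.
\]
By \eqref{eq:tail} and Lemma \ref{lem:step}, the same sum for $\nu$ is $(\eps/2)(1+O(M^{-1/8}))$. Since $a=(1-v^2)/2$, it follows that $\log\Lambda=\eps(a+O(M^{-1/8}))$.

(2) If $w\le2$, the last coordinate of $S$ lies in a circle of length at most $2/\ell$, and it can be ignored here and in (3). If $w\ge3$, lift $P_h$ to the kernel of the walk on $\Z^3$, and lift $\nu$ by choosing shortest representatives. It suffices to treat the lifted path.

Up to a horizontal rotation, the increments of $S$ are $z/\ell-v\eps\bu$. Their law is a mixture of the tilted $P_h$ and, with weight $O(\eps)$, the tilted $\nu$. Under the tilted $P_h$, the three coordinates are independent, and each is an affine function of a difference of Poisson variables. Each has mean $O(\eps^2)$, variance $\eps+O(\eps^2)$ and fourth moment $O(\eps^2)$, and its exponential moments are bounded. Together with \eqref{eq:tail}, this shows that every coordinate $\Delta$ of the mixture satisfies $|\hE\Delta|\le C\eps^{5/4}$ and $\hE[\Delta^2e^{K|\Delta|}]\le C_K\eps$. Hence
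\[
\hE e^{\lambda\Delta}\le\exp\big(C_K\eps(\lambda^2+|\lambda|\eps^{1/4})\big),\qquad|\lambda|\le K .
\]
Apply the maximal inequality to the corresponding exponential supermartingales with $\lambda=\pm K/\sqrt t$, noting that $\eps^{1/4}\sqrt t\le1$. Since $K$ is arbitrary, (2) follows.

(3) Replace every increment drawn from the tilted $\nu$ by an independent one drawn from the tilted $P_h$. By \eqref{eq:tail}, the expected total size of the changes until time $L^3$ is at most $CL^3\eps^{1/4}$. The total therefore exceeds $1/20$ with probability at most $CL^3M^{-1/8}$.

Centering the new increments changes the path by $O(L^3\eps)$. Use the Skorokhod embedding to realize the three centered coordinates in independent Brownian motions. The time increments of each embedding have mean $\eps+O(\eps^2)$ and variance $O(\eps^2)$. By Kolmogorov's inequality, all embedding times are within $\eps^{1/4}$ of their grid times, except with probability $CL^3\eps^{1/2}$. The probability that one of the Brownian motions oscillates by more than $1/100$ on a subinterval of $[0,2L^3]$ of length $2\eps^{1/4}$ is at most $CL^3\eps^{-1/4}\exp(-c\eps^{-1/4})$. These error probabilities sum to less than $M^{-1/9}$, and (3) follows by rotation invariance.

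(4) Let $\|\cdot\|_1$ and $\|\cdot\|_\infty$ be the norms with the submultiplicative weight $e^{3|z|/\ell}$. For $h\le t\le4\tau$, we have $\|P_t\|_1\le C$ and $\|P_t\|_\infty\le C/V(t)$. Also, $\|\nu\|_1\le C\eps$ and $\|\nu\|_\infty\le C/V(h)$. Expand $\mu^{*j}=\sum_i\binom jiP_{(j-i)h}*\nu^{*i}$. Put the supremum norm on $P_{(j-i)h}$ if $i\le j/2$, and on one factor $\nu$ otherwise. This yields
\[
\|\mu^{*j}\|_\infty\le\frac{C(1+C\eps)^j}{V(jh/2)}+\frac{C2^j(C\eps)^{(j-1)/2}}{V(h)}\le\frac C{V(jh)},
\]
where we used $V(jh)\le j^{3/2}V(h)$. \qed

\subsection{Proof of Lemma \ref{lem:strip}}\label{pf:strip}

Let $q_t$ be the transition density of Brownian motion killed on leaving an interval of length $W$, and let $d(x)$ be the distance from $x$ to the endpoints. Then
\begin{align}
e^{\pi^2t/(2W^2)}q_t(x,y)&\le Cd(x)d(y)\big(W^{-3}+t^{-3/2}1_{\{|x-y|\le W/5\}}\big),&&t>0,\label{eq:BMup}\\
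e^{\pi^2t/(2W^2)}q_t(x,y)&\ge c\,d(x)d(y)W^{-3},&&t\ge W^2.\label{eq:BMlow}
\end{align}
To see this, scale the interval to $(0,1)$. The series $q_t(x,y)=2\sum_{k\ge1}e^{-\pi^2k^2t/2}\sin(k\pi x)\sin(k\pi y)$ and the bound $|\sin k\pi x|\le k\sin\pi x$ give \eqref{eq:BMlow}, and they give \eqref{eq:BMup} without the indicator. If $t\le1$ and $x-y>1/5$, the method of images shows that $\partial_x\partial_yq_t$ is bounded on $[x,1]\times[0,y]$. Since $q_t$ vanishes at the endpoints, $q_t(x,y)\le C(1-x)y\le Cd(x)d(y)$ in this case.

We use Lemma \ref{lem:tilt}(3) and the interval $(-2,L+2)$, for which $(a-\pi^2/(2W^2))t\le C$. Failure of the coupling contributes at most $e^{2aT}M^{-1/9}\le L^{-6}$ to $Q_t$. Part (1) is trivial for $t<1$, and otherwise it follows from \eqref{eq:BMup}. If $x-y>L/2$, part (2) also follows from \eqref{eq:BMup}, since the indicator vanishes. If $x-y\le L/2$, it follows from $Q_t\le e^{2aT}\le CL^{-6}e^{L/40}$.

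For $t\ge1$, the probability that $B'_t$ lies in a given ball of radius 2 is at most $C\alpha_t$, where
\[
\alpha_t:=\frac{\min\{w,\ell\}}{\sqrt t\,\min\{w,\ell\sqrt t\}}\ge L^{-3}.
\]
Since $B'$ is independent of $B$, the same argument shows that (2) gains a factor $C\alpha_t$ if we also require $Y_t$ to lie in a given unit ball.

For (3), sort the paths by their coordinates at time $t-1$, using a partition into boxes of diameter at most 1 of which $O(1+r^3)$ lie within any distance $r$. By \eqref{eq:m21} and the last observation, the mass reaching a box at height $y'$ is at most $Ce^{v(x-y')}L^{-3}e^{(L-x+y')/20}\alpha_t$. If the box is at distance $r$ from the final point, the last unit of time contributes at most $Ce^{-3r}/V(\tau)$ by Lemma \ref{lem:tilt}(4). Since $V(\tau)\asymp\ell^2\min\{w,\ell\}$, the total mass is at most
\[
\frac{Ce^{v(x-y)}e^{(L-x+y)/20}}{L^3\ell^2\sqrt t\,\min\{w,\ell\sqrt t\}}
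\le\frac{L^3}t\cdot\frac{Ce^Le^{-0.9(L-x+y)}}{\ell^2L^{9/2}\min\{w,\ell L^{3/2}\}} .
\]
Now apply \eqref{eq:volume}. \qed

\subsection{Proof of Lemma \ref{lem:upper}}\label{pf:upper}

The functional $\Psi$ is subadditive. Indeed, if $e^{m/4}=\sum_ie^{m(A_i)/4}$, then $(\log f)'\ge1/2$ gives
\[
\sum_{z\in\bigcup_iA_i}f(X(z)-m)\le\sum_ie^{(m(A_i)-m)/2}\le1,
\]
so $m(\bigcup_iA_i)\le m$. By additivity and the Markov property of $\eta$, we may therefore start at time 0 from a finite set $A$ contained in one column. Choose the origin of the coordinates so that $m(A)=0$ and $U:=|Y|/L^{3/2}$ is at most 3 on $A$. We must show that $\E\Psi(\eta_T^A)\le C$. We take $\mu=\mu^+$, and $k$ denotes a nonnegative integer.

\medskip\noindent{\bf Step 1: Estimate for one lineage.}
Let $T'\le T$ be a grid time, and let $\theta$ be the first time at which $X_t\ge L+k$ or $t=T'$. We claim that for every starting point,
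\begin{equation}\label{eq:one}
\hE\big[e^{a\theta}\delta(X_\theta)e^{U_\theta/4};\ X_t>-U_t\text{ for all }t\le\theta\big]\le Ce^{k/20}\delta(X_0)e^{U_0/2}.
\end{equation}
Since $\delta(x+y)\le\delta(x)e^{|y|}$, Lemma \ref{lem:tilt}(2) handles the event $\{\theta\le1\}$. By Cauchy--Schwarz and Lemma \ref{lem:tilt}(2), failure of the Brownian coupling contributes at most $CLe^{aT}M^{-1/18}e^{U_0/4}\le Ce^{U_0/4}$.

Consider what remains of the event in \eqref{eq:one}. Condition on $B'$, and set $J:=1+\max_{t\le T}|B'_t|/L^{3/2}$. Then $U_t\le J$ and $B_t\in[-J-1,L+k+1]$ for $t\le\theta$. Let $q_t$, $d$ and $W$ refer to the interval $(-J-2,L+k+2)$, and put $\lambda:=\pi^2/(2W^2)$. We have
\[
(a-\lambda)T\le\pi^2(W-L)T/L^3\le(J+k+4)/1000,\qquad d(X_0)\le C(J+k)\delta(X_0).
\]
If $\theta=T'$, then $\delta(X_\theta)\le Cd(B_{T'})$. The principal eigenfunction of the interval is comparable to $d$, so
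\[
\int q_{T'}(X_0,y)d(y)\,dy\le Ce^{-\lambda T'}d(X_0).
\]
If $\theta<T'$ and $n\le\theta<n+1$ for an integer $n\ge1$, then $\delta(X_\theta)=4$. Moreover, $B$ stays in the interval until time $n$ and exceeds $L+k-1$ during $[n,n+1]$. By \eqref{eq:BMup}, this has probability at most
\[
C\int q_n(X_0,y)e^{-(L+k+2-y)}\,dy\le Ce^{-\lambda n}r_n\,d(X_0).
\]
Summing over $n\le T$, the two cases contribute at most $C\delta(X_0)(J+k)e^{(J+k)/1000+J/4}$ given $B'$. Since $T\le L^3$, we have $\E e^{J/2}\le Ce^{U_0/2}$, and \eqref{eq:one} follows.

\medskip\noindent{\bf Step 2: Decompose at the last visit to the saturated region.}
Call a path \emph{open} if each of its sites after the first belongs to the dual started from the preceding site one grid time earlier. A path is open with probability equal to its mass, and $\eta_t^A$ consists of the endpoints at time $t$ of open paths from $A$. Stop each path when its height first reaches $L+k$ or more, or at time $T$. Let $\Sigma_k$ be the sum of $f(X)e^{U/4}$ over the distinct space-time endpoints of stopped open paths from $A$. We claim that
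\begin{equation}\label{eq:Sigma}
\E\Sigma_k\le Ce^{k/20}.
\end{equation}

Let $\mathcal B:=\{X\le-U\}$. Fix a site $z$ with coordinates $X,U$ at an integer time $n\le T$. Consider the stopped open paths from $(z,n)$ that avoid $\mathcal B$ from time $n+1$ on. Write $\Omega:=\max_{t\le1}|S_t-S_0|$. By \eqref{eq:m21}, Lemma \ref{lem:tilt}(1), and \eqref{eq:one} applied after one unit of time, the expected sum of $f(X)e^{U/4}$ over their endpoints is at most
\begin{equation}\label{eq:contrib}
Ce^{k/20}f(X)e^{U/2}\,\hE e^{2\Omega}\le Ce^{k/20}f(X)e^{U/2}.
\end{equation}
A visit to $\mathcal B$ during the first unit of time forces $2\Omega\ge(X+U)_+$. For paths making such a visit, Lemma \ref{lem:tilt}(2) therefore improves \eqref{eq:contrib} by a factor $Ce^{-3(X+U)_+}$.

Paths from $A$ that avoid $\mathcal B$ from time 1 on contribute at most $Ce^{k/20}$ to $\E\Sigma_k$, by \eqref{eq:contrib} and $m(A)=0$. For any other path, let $n\ge1$ be the integer part of the time of its last visit to $\mathcal B$, and let $z$ be its site at time $n$. The event $\{z\in\eta_n^A\}$ is independent of the graphical construction after time $n$, and it has probability at most $C\beta$ by Lemma \ref{lem:density}. The endpoints of these paths thus contribute at most
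\[
Ce^{k/20}\beta\sum_{n=1}^T\sum_{z\in\Gamma}f(X)e^{U/2-3(X+U)_+}.
\]
Since $f(X)\le Ce^{-L}e^{vX+X_+/4}$, the summand is at most $Ce^{-L}e^{-U/3-|X+U|/2}$. A column contains at most $C\ell^2L^{3/2}\min\{w,\ell L^{3/2}\}$ sites with height in a given unit interval. Also, $U$ varies by at most 3 within a column, and at most $C(1+r)^2$ columns meet $\{U\le r\}$. The last display is therefore at most
\[
Ce^{k/20}\beta Te^{-L}\ell^2L^{3/2}\min\{w,\ell L^{3/2}\},
\]
and \eqref{eq:volume} gives \eqref{eq:Sigma}.

\medskip\noindent{\bf Step 3: Take a fractional moment.}
Let $k^*$ be the least $k$ such that all sites of $\eta_t^A$ have height below $L+k$ at all grid times $t\le T$. If $k^*>k$, then $\Sigma_k\ge f(L+k)\ge e^{0.95k}$. Hence $\P(k^*>k)\le Ce^{-0.9k}$, and by Cauchy--Schwarz,
\[
\E\Sigma_{k^*}^{1/2}\le\sum_{k\ge0}\big(\E\Sigma_k\cdot\P(k^*\ge k)\big)^{1/2}\le C .
\]
Let $Z_j$ be the sum of $f(X)$ over $\eta_T^A\cap\mathcal C_j$, and let $U^{(j)}$ be the infimum of $U$ on $\mathcal C_j$. For $k=k^*$, no open path from $A$ is stopped before time $T$, so $Z_j\le e^{-U^{(j)}/4}\Sigma_{k^*}$. The bounds on $(\log f)'$ give $e^{m(\eta_T^A\cap\mathcal C_j)/4}\le Z_j^{1/2}+Z_j^{1/6}$. Summing over $j$, we get $\Psi(\eta_T^A)\le C(1+\Sigma_{k^*}^{1/2})$. \qed

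\subsection{Proof of Lemma \ref{lem:reach}}\label{pf:reach}

Here and in the next proof, $\mu=\mu^-$.

\medskip\noindent{\bf Step 1: Produce many particles.}
Run the branching random walk without deletion until time $b$. By \eqref{eq:m21} at the first passage above $L-b$, the probability that some line exceeds $L-b$ is at most $Ce^{(a-v)b}\le Ce^{-b/2}$. A line that falls below $L-5b$ has gained height at least $b$ in the frame associated with $-\bu$, so the same bound applies to this event.

Let $N_t$ be the number of particles. Each has two children with probability at least $\eps/3$, and otherwise one. The inequality between the harmonic and arithmetic means gives $\E[1/N_{t+\eps}\mid N_t]\le(1-\eps/6)/N_t$, so $\E[1/N_b]\le e^{-b/6}$. Thus, with probability at least $1-Ce^{-b/12}$, the process $\varphi_b$ has at least $e^{b/12}$ particles, all with heights in $[L-5b,L-b]$.

\medskip\noindent{\bf Step 2: Apply the second moment method to each particle.}
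Fix one of these particles, of height $x$. Let $Z$ count its descendants at times in $I_b$ that have height at least $x-1$ and whose lines stay in $[x+2-L+25b,\,x+2]$ from time $b$ on. This interval lies in $[20b,L]$, and $x-1\ge L-6b$. It suffices to prove that $\P(Z>0)\ge ce^{-b/50}$. The particles from Step 1 then all fail with conditional probability at most $\exp(-ce^{b/12-b/50})\le Ce^{-b}$.

Shift time by $-b$, and shift heights so that $x=L-2$ and the interval is $[25b,L]$. Apply \eqref{eq:BMlow} to $(25b+1,L-1)$, whose length $W$ satisfies
\[
2T\big(\pi^2/(2W^2)-a\big)\le2\pi^2T(25b+2)/W^3\le b/150 .
\]
Equation \eqref{eq:m21} and Lemma \ref{lem:tilt} then give
\[
\E Z\ge|I_b|\big(cL^{-3}e^{-b/150}-Ce^{2aT}M^{-1/9}\big)\ge ce^{-b/100},
\]
since $|I_b|\ge cL^3/b^2$ and $b\le\sqrt L$.

We have $Z\le Z'$, where $Z'$ counts the descendants at integer times $n\le2T$ that have height at least $L-3$ and whose lines stay in $[0,L]$. By \eqref{eq:m21} and Lemma \ref{lem:strip}(1), a particle of height $y$ at any grid time contributes at most $Ce^{-0.9(L-y)}$ to $Z'$ on average, counting itself and its descendants. Pairs in which the particles coincide or one descends from the other therefore contribute at most $C$ to $\E[Z'^2]$.

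Classify the other pairs by their last common ancestor. At grid time $t$, the mean number of particles with height within 1 of $L-j$ whose lines have stayed in $[0,L]$ is at most $Cr_te^{1.05j}$, again by Lemma \ref{lem:strip}(1). Each has two children with probability $O(\eps)$. By \eqref{eq:tail}, it is thus the last common ancestor of at most $C\eps e^{-1.8j}$ counted pairs on average. Consequently,
\[
\E[Z'^2]\le C+C\sum_{t\in\eps\Z\cap[0,2T]}\eps r_t\sum_{j\ge0}e^{-0.75j}\le C .
\]
Hence $\P(Z>0)\ge(\E Z)^2/\E[Z^2]\ge ce^{-b/50}$. \qed

\subsection{Proof of Lemma \ref{lem:collide}}\label{pf:collide}

\noindent{\bf Step 1: Construct the coupling.}
We find $\varphi$ inside the free process by marking particles, starting with the initial one. The particles marked at a grid time are the parents for the next step. The first daughter of each parent in that step is marked until she meets her parent, if she does so within the step. At the end of the step, particles with height outside $[20b,L]$ lose their marks.

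We obtain $\eta$ from the same free process by the following rule. If a parent meets her marked daughter, the parent is kept. At any other meeting of two living particles, a marked one is kept if there is one. A particle of $\varphi$ is then alive unless the family of one of its ancestors has \emph{collided} with another family of $\varphi$, meaning that members of the two have been at the same site at the same time.

Call a family \emph{tame} if its members stay within distance $\ell$ of its starting site. By the exponential maximal inequality for walks, a family fails to be tame with probability at most $C\exp(-\eps^{-1/4})$. By \eqref{eq:m21}, the mean size of $\varphi_t$ is at most $Ce^{2aT+L}\le M^2$ for $t\le2T$. So all families up to time $2T$ are tame, except with probability $Ce^{-b}$.

Call a particle \emph{spoiled} if the families of all its ancestors are tame and one of them has collided with another tame family of $\varphi$. It suffices to bound by $Ce^{-b}$ the expected number of spoiled particles of height at least $L-6b$ at integer times $n\le2T$.

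\medskip\noindent{\bf Step 2: Introduce the spine.}
Identity \eqref{eq:m21} extends to functionals of the undeleted branching random walk with a distinguished line, called the spine \cite{Ly}. Under $\hP$, each step $[s,s+\eps]$ of the spine carries a family and a chosen child. These pairs are i.i.d. Their law has density $\Lambda^{-1}e^{v(z\cdot\bu/\ell-v\eps)}$ with respect to the law of a family times counting measure on its children, where $z$ is the displacement of the chosen child. The other child, if there is one, starts an independent ordinary branching random walk. The density is bounded on tame families.

Let $\mathcal G_n$ be the event that the spine stays in $[20b,L]$ until time $n$ and $X_n\ge L-6b$. The expectation we need to bound is at most
\begin{equation}\label{eq:spoiled}
Ce^{4b}\sum_{n\le2T}e^{an}\,\hP(\mathcal G_n,\ \text{the spine particle at time $n$ is spoiled}).
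\end{equation}
Let $\chi_s$ indicate that the spine's family on $[s,s+\eps]$ is tame and has two children. If this family is tame, let $\kappa_s$ be the sum over $z\in\Gamma$ of the conditional probability that an independent family started at $z$ at time $s$ is tame and collides with it. Otherwise, let $\kappa_s:=0$. Then
\begin{equation}\label{eq:marks}
\hE\chi_s\le C\eps,\qquad\hE\kappa_s\le Ch/G\le C\eps/\beta .
\end{equation}
For the second bound, use the bounded density to return to two ordinary families, condition on the birth times, and ignore removals. This leaves at most four pairs of independent walks. For each pair, the meeting probability summed over $z$ is the mean number of sites visited by their difference. That number is at most $1+2\int_0^h\gamma\le Ch/G$.

If the spine is spoiled, there are grid times $s<t<n$ such that $\chi_s=1$, and the sibling produced at time $s+\eps$, or one of its descendants, has a tame family which collides with the spine's tame family on $[t,t+\eps]$. We distinguish two ranges of $t-s$.

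\medskip\noindent{\bf Step 3: Close relatives, $t-s\le4$.}
If $t=s+\eps$, then either the two siblings themselves meet during the next step, or one of them gives birth during it. By the bounded density and Lemma \ref{lem:escape}, the $\hP$-probability of this case is at most
\[
C\beta\int_0^h\big(\gamma(r)-\gamma(r+h)\big)\,dr+C\eps\beta h\le C\eps M^{-1/3}.
\]
If $t=s+(j+1)\eps$ with $j\ge1$, the probability is at most $\hE\chi_s\cdot\hE\kappa_t\cdot\sup_z\mu^{*j}(z)$. By \eqref{eq:marks}, Lemma \ref{lem:tilt}(4) and \eqref{eq:sizes}, the sum over $j$ is at most
\[
C\eps\sum_{j\le4/\eps}\frac h{GV(jh)}\le C\eps\Big(\frac{\log(1/\eps)}{Gw}+\frac1{\sqrt h}\Big)\le C\eps M^{-1/3}.
\]
Summing over $s$ and $n$, close relatives contribute at most $Ce^{4b}T^2e^{2aT}M^{-1/3}\le Ce^{-b}$ to \eqref{eq:spoiled}, since $b\le\sqrt L$.

\medskip\noindent{\bf Step 4: Distant relatives, $t-s>4$.}
Group the pairs $(s,t)$ by $i:=\lfloor s\rfloor$ and $j:=\lfloor t\rfloor$, so that $i+4\le j<n$. Define
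\[
\Theta_i:=\sum_{s\in\eps\Z\cap[i,i+1)}(\chi_s+\beta\kappa_s),\qquad\Omega_i:=\max_{i\le s\le i+1}|X_s-X_i| .
\]
These variables are independent of the spine up to time $i$. By \eqref{eq:marks}, Lemma \ref{lem:tilt}(2) and Cauchy--Schwarz,
\begin{equation}\label{eq:block}
\hE\big[\Theta_i^{1/2}e^{\Omega_i}\big]\le C .
\end{equation}

Condition on the spine and its families. By tameness, the sibling has height within $\Omega_i+2$ of $X_i$, and the colliding descendant has height within $\Omega_j+2$ of $X_j$. The line joining them stays in $[0,L]$ and lasts at least $(j-i)/2\ge2$ units of time. By Lemma \ref{lem:strip}(3), the conditional mean number of collisions associated with $(i,j)$ is at most
\[
C\,\Theta_i\Theta_j\,e^{\Omega_i+\Omega_j}\,\frac{L^3}{j-i}\,e^{-0.9(L-X_i+X_j)} .
\]
The conditional probability of at least one such collision is at most the square root of this expression, because $\min\{1,x\}\le\sqrt x$. Taking the square root avoids a logarithmic loss in the sum over $j$.

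We now average over the spine on $\mathcal G_n$. Fix $x=\lfloor X_i\rfloor\le L$ and $y=\lfloor X_j\rfloor\ge20b$, and apply the Markov property at times $j+1$, $j$, $i+1$ and $i$. By Lemma \ref{lem:strip}(1)--(2), the intervals $[0,i]$, $[i+1,j]$ and $[j+1,n]$, each with its share of the factor $e^{an}$, contribute at most
\[
Cr_i\,e^{(2b+L-x)/20},\qquad CL^{-3}e^{(L-x+y+\Omega_i)/20},\qquad CL^{-3}e^{(y+\Omega_j+6b)/20},
\]
respectively. The two unit intervals are handled by \eqref{eq:block}. Distant relatives therefore contribute to \eqref{eq:spoiled} at most
\[
Ce^{4.4b}\sum_{x\le L,\ y\ge20b}e^{-0.35(L-x+y)}\ \sum_{0\le i<j<n\le2T}\frac{r_i}{L^6}\Big(\frac{L^3}{j-i}\Big)^{1/2}.
\]
The first sum is at most $Ce^{-7b}$, and the second is at most $C$. \qed

\subsection{Proof of Lemma \ref{lem:lower}}\label{pf:lower}

Start $\eta$ from one site of height 0, and let $X_n^*$ be the greatest height in $\eta_n$. By Lemmas \ref{lem:reach} and \ref{lem:collide}, for each integer $b$ with $2\le b\le\sqrt L$,
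\[
\P(X_n^*<-4b\text{ for all }n\in I_b)\le Ce^{-b/12}.
\]
The windows $I_b$ are disjoint, occur in increasing order, and lie in $[T,2T)$. Let $\sigma$ be the first $n$ such that $n\in I_b$ and $X_n^*\ge-4b$ for one of these $b$, and put $\sigma:=2T$ if there is none. Then $\sigma$ is a stopping time with
\[
\P(\sigma\in I_b)\le Ce^{-b/12},\qquad\P(\sigma=2T)\le Ce^{-\sqrt L/12}.
\]
The dual contains a walk started from the initial site, whose height at time $2T$ has second moment $O(T^2)$. By Cauchy--Schwarz,
\[
\E(-X_\sigma^*)_+\le C\sum_{b\ge2}be^{-b/12}+CTe^{-\sqrt L/24}\le C .
\]

At time $\sigma$, keep one highest particle and repeat the procedure from it. By additivity, the resulting process is contained in $\eta$. By the strong Markov property, the successive rounds are i.i.d.\ up to translation. Each round lasts at least $T$ and has expected loss of height at most $C$. During a round, the greatest height is bounded below by that of a walk run for at most $2T$ units of time, whose maximal loss is integrable. The strong law of large numbers now gives
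\[
\liminf_{t\to\infty}\frac{R_{t\tau}/\ell-vt}{t}\ge-\frac CT\qquad\text{a.s.},
\]
which is the claim. \qed

\end{document}
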